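\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fhi}{\varphi}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Pu}{\mathcal{P}}
\newcommand{\ms}{\mathsf{m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\begin{document}

\title[The sharp exponent for HJB equations in random media]{The sharp exponent in stochastic homogenization of Hamilton--Jacobi--Bellman equations with rough coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
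\subjclass[2020]{35B27, 35J60, 35R60}
\keywords{Stochastic homogenization, nondivergence-form elliptic PDE, HJB equation, convergence rate, Cordes condition}

\begin{abstract}
We determine the optimal exponent in the stochastic homogenization of $F(D^2u_\eps,\frac{\cdot}{\eps})=f$ in a bounded convex domain, where $F$ is a convex, uniformly elliptic operator generated by independent random variables on the lattice. Neither $F$ nor the effective operator is assumed differentiable, and no constant depends on the spatial regularity of the coefficients. In the first part, we prove that for $f\in C^{0,\gamma}$ the error in the maximum norm is at most $\eps^{\gamma/(1+\gamma)}$ up to logarithms, in every dimension $n\geq2$ and for every ellipticity ratio. For Lipschitz data, this replaces the small unspecified exponent known so far by $\frac12$. The estimate extends to discontinuous coefficients of Cordes type. In the second part, we construct for each larger exponent a fixed equation for which the corresponding estimate fails almost surely.
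\end{abstract}

\maketitle

\section{Introduction}

This article concerns the speed at which the solution of
\begin{align}\label{ueps}
F\left(D^2u_\eps,\frac{\cdot}{\eps},\omega\right)=f\quad\text{in }\Omega,\qquad u_\eps=g\quad\text{on }\partial\Omega
\end{align}
converges as $\eps\searrow0$. Here $\Omega\subset\R^n$, $n\geq2$, is bounded and convex. The operator $F$ is uniformly elliptic, convex in its first argument, and depends locally on an i.i.d.\ family $\omega$. The model case is the Hamilton--Jacobi--Bellman (HJB) operator $\sup_a\{A^a(y,\omega):M+c^a(y,\omega)\}$. The limit solves a deterministic problem
\begin{align}\label{u}
\bar F(D^2u)=f\quad\text{in }\Omega,\qquad u=g\quad\text{on }\partial\Omega;
\end{align}
see \cite{PV82} for linear and \cite{CSW05} for nonlinear equations.

For nonlinear equations, Caffarelli and Souganidis \cite{CS10} obtained a subalgebraic rate. Armstrong and Smart \cite{AS14} then proved a rate $\eps^\alpha$ for Lipschitz data, with a small $\alpha>0$ depending on the dimension and the ellipticity. To our knowledge, no explicit exponent has been published since, even for convex $F$. Optimal estimates are available for linear equations \cite{AL17,GT25} and for nonlinear equations in divergence form \cite{FN21}. They use correctors that depend regularly on the macroscopic gradient or Hessian. For HJB equations this is not available, since $\bar F$ may have corners.

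Our starting point is the periodic linear theory of Sprekeler \cite{Spr24}, which treats merely bounded coefficients under the Cordes condition. It rests on an $L^2$-bound for the invariant measure and gives the rate $\eps$ in $L^\infty$ when $n\leq3$ and $u\in H^4$. For periodic nonlinear equations we refer to \cite{CM09,KL16,ST26}. We ask what rate remains when periodicity, linearity and the regularity assumption on $u$ are all removed. The first goal of the paper is the estimate
\begin{align}\label{intro rate}
\E\big[\|u_\eps-u\|_{L^\infty(\Omega)}^q\big]^{1/q}\leq C(q\lvert\log\eps\rvert)^C\,\eps^{\frac{\gamma}{1+\gamma}}\qquad\text{for }f\in C^{0,\gamma}(\overline\Omega),\ 0<\gamma\leq1,\ q\geq1.
\end{align}
It requires no Cordes condition, and $C$ is independent of the modulus of continuity of the coefficients. The second goal is to show that the exponent in \eqref{intro rate} cannot be increased. Thus the optimal exponent for HJB equations with Lipschitz data is $\frac12$.

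Several ingredients come from earlier work. Large-scale regularity by compactness is due to Avellaneda and Lin \cite{AL89}. Its combination with concentration inequalities and a dyadic comparison of cell problems follows Armstrong and Lin \cite{AL17}; see also \cite{GO11}. We replace their Green function estimates by an $\ell^2$-bound that follows from the Aleksandrov--Bakelman--Pucci (ABP) inequality. The upper bound on $u_\eps-u$ uses averaging of supersolutions, as in Krylov's analysis of difference schemes \cite{Kry00}. As for such schemes \cite{BJ07}, the opposite bound is harder. For it, we show that $\E u_\eps$ satisfies a family of translation-invariant mean value inequalities, and that each of them can be inverted against one common positive kernel.

We do not optimize the logarithms, and we use a product structure where \cite{AS14} needs only a finite range of dependence. The exponent is optimal in the class of all ellipticity ratios. For a fixed ratio, or for smoother $f$, a better one may hold.

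The paper is organized as follows. Section \ref{Sec:Frame} contains the assumptions and notation. In Section \ref{Sec:Hom}, we estimate the cell problem (Theorem \ref{Thm:cell}), state the main result (Theorem \ref{Thm:rate}), and extend it to discontinuous coefficients. Section \ref{Sec:Opt} presents the example showing optimality (Theorem \ref{Thm:opt}). All proofs are given in Section \ref{Sec:Pfs}.

\section{Framework}\label{Sec:Frame}

Fix $0<\lambda\leq\Lambda$, $K\geq0$ and $\varrho\geq\sqrt n$. Let $\Pu^+(M)$ and $\Pu^-(M)$ be the maximum and minimum of $A:M$ over $\lambda I\leq A\leq\Lambda I$. Let $\omega=(\omega_j)_{j\in\Z^n}$ be i.i.d.\ with values in a standard Borel space. We assume that the measurable function $F(M,y,\omega)$ has the following properties for every $\omega$.
\begin{itemize}
\item[(F1)] $F$ is convex in $M\in\R^{n\times n}_{\mathrm{sym}}$, $\lvert F(0,y,\omega)\rvert\leq K$, and
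\[\Pu^-(M-M')\leq F(M,y,\omega)-F(M',y,\omega)\leq\Pu^+(M-M').\]
\item[(F2)] $F(M,y+j,\omega)=F(M,y,\omega_{\cdot+j})$ for $j\in\Z^n$, and $F(\cdot,y,\omega)$ depends only on those $\omega_j$ with $\lvert j-y\rvert\leq\varrho$.
\item[(F3)] $\lvert F(M,y,\omega)-F(M,y',\omega)\rvert\leq K'(1+\lvert M\rvert)\lvert y-y'\rvert$ for some $K'<\infty$.
\end{itemize}
Let $\gamma\in(0,1]$, $f\in C^{0,\gamma}(\overline\Omega)$, and let $g$ have finite norm in $C^2(\R^n)$. Constants $c,C>0$ depend only on $n,\lambda,\Lambda,K,\varrho,\gamma,\diam\Omega$ and the norms of $f$ and $g$. In particular, they never depend on $K'$. We usually omit $\omega$.

We freely use the comparison principle, the ABP inequality, the Krylov--Safonov Harnack and H\"older estimates, and the interior $C^{2,\alpha}$ theory for convex equations \cite{CC95,GT01}. The nonlinear Dirichlet problems below have unique solutions, of class $C^2$ inside and continuous up to the boundary. Linear problems whose coefficients are continuous in the interior are solved in $W^{2,n}_{\mathrm{loc}}$, continuously up to the boundary \cite[Theorem 9.30]{GT01}. Comparison with a paraboloid shows that
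\begin{align}\label{comp}
F(M+D^2v,y)\geq t,\quad F(M+D^2v',y)\leq t'\ \text{ in }B_r\quad\Longrightarrow\quad t-t'\leq Cr^{-2}\osc_{B_r}(v-v').
\end{align}

We write $[w]_D$ for the distance in $L^\infty(D)$ from $w$ to the affine functions, and $Q_M(y):=\frac12My\cdot y$. We fix an even mollifier $\fhi\geq0$ supported in $B_1$ with $\lvert\nabla\fhi\rvert^2\leq C\fhi$, and set $\fhi_s:=s^{-n}\fhi(\frac{\cdot}{s})$.

Given $N\geq3$, a random variable $Y\geq0$ and a number $Z>0$, we write $Y\prec Z$ if
\[\E[Y^q]^{1/q}\leq C(q\log N)^CZ\qquad\forall q\geq1.\]
The letter $\Y\geq1$ denotes a random variable with $\Y\prec1$, and $L$ denotes a number at most $C(\log N)^C$. Both may change from line to line. The relation $Y\prec1$ is preserved by sums, products and fixed powers. It is also preserved by maxima of $N^C$ variables with common constants, as one sees by using the moment of order $q+\log N$. Replacing $N$ by a fixed power of $N$ only changes constants, and we do so without comment.

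A \emph{lattice ball} is a ball $B=B_r(j)$ with $j\in\Z^n$ and $r\in\N$. The \emph{corrector} $v_{M,B}$ is the solution of
\begin{align}\label{corr}
F(M+D^2v,y)=\bar F(M)\quad\text{in }B,\qquad v=0\quad\text{on }\partial B.
\end{align}
It satisfies $\lvert v_{M,B}\rvert\leq C(1+\lvert M\rvert)r^2$ and $\lvert v_{M,B}-v_{M',B}\rvert\leq C\lvert M-M'\rvert r^2$.

\begin{thrm}[a suboptimal rate, \cite{AS14}]\label{Thm:AS}
Assume {\rm(F1)--(F3)}. The effective operator $\bar F$ satisfies {\rm(F1)}, and there is $\alpha\in(0,1]$, depending only on $n,\lambda,\Lambda$, such that for all $M$ and all lattice balls $B$ of radius $r$,
\[\mathbb P\big(\|v_{M,B}\|_{L^\infty}>C(1+\lvert M\rvert)r^{2-\alpha}\big)\leq Ce^{-r}.\]
\end{thrm}

This is the main theorem of \cite{AS14}, whose constants do not depend on $K'$. It is applied in a ball with zero data to $X\mapsto t^{-1}(F(M+tX,ky)-\bar F(M))$, where $t=1+\lvert M\rvert$ and $k>2\varrho$ is an integer. Convexity of $\bar F$ follows from \eqref{comp}, since an average of solutions is a supersolution.

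For $\beta\in(0,1]$, we say that $(\mathrm C_\beta)$ holds if for each $N$ there is $\Y$ such that
\begin{equation*}
\|v_{M,B_r(j)}\|_{L^\infty}\leq\Y(1+\lvert M\rvert)r^{2-\beta}\qquad\text{whenever }r,\lvert j\rvert,\lvert M\rvert\leq N.
\tag{$\mathrm C_\beta$}
\end{equation*}
By the Lipschitz dependence on $M$ and a net argument, it suffices to check this for each fixed $M$ and $B$. Hence $(\mathrm C_\alpha)$ holds.

\section{Homogenization}\label{Sec:Hom}

We assume (F1)--(F3) until Section \ref{Sec:disc}.

\subsection{Preliminaries}\label{Sec:Prelim}

The first lemma is deterministic.

\begin{lmm}[improvement of quadratic approximation]\label{Lmm:step}
There are $\theta,c_1\in(0,\frac14)$ and $C_1$, depending only on $n,\lambda,\Lambda$, with the following property. Let $r,s>0$, let $p$ be a quadratic polynomial with Hessian $M$, and let $w\in C^2(B_r)$ satisfy
\[\lvert w-p\rvert\leq sr^2,\qquad\lvert F(D^2w,y)-\bar F(M)\rvert\leq c_1s\qquad\text{in }B_r.\]
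Suppose that whenever $\lvert M'-M\rvert\leq s/c_1$, the equation $F(M'+D^2v,y)=\bar F(M')$ has a solution in $B_r$ with $\lvert v\rvert\leq c_1sr^2$. Then there is a quadratic polynomial $p'$ with
\[\bar F(D^2p')=\bar F(M),\qquad\|w-p'\|_{L^\infty(B_{\theta r})}\leq s(\theta r)^2,\qquad\|p'-p\|_{L^\infty(B_r)}\leq C_1sr^2.\]
\end{lmm}

Iterating it gives bounds down to the unit scale.

\begin{lmm}[large-scale regularity]\label{Lmm:reg}
There is $\Y$ such that the following hold.
\begin{itemize}
\item[(i)] Let $4\leq R\leq N$, $\lvert y\rvert\leq N$ and $1\leq s\leq N$. If $\lvert F(D^2w,\cdot)\rvert\leq s$ in $B_R(y)$ and $[w]_{B_R(y)}\leq sR^2$, then $\lvert w-w*\fhi\rvert+\lvert D^2(w*\fhi)\rvert\leq\Y s$ in $B_{R/2}(y)$.
\item[(ii)] Suppose $(\mathrm C_1)$ holds. If $4\leq r\leq N$ and $\lvert j\rvert,\lvert M\rvert\leq N$, then $v=v_{M,B_r(j)}$ satisfies
\[\lvert v-v*\fhi\rvert+\lvert\nabla(v*\fhi)\rvert+\lvert D^2(v*\fhi)\rvert\leq\Y(1+\lvert M\rvert)\qquad\text{in }B_{r/2}(j).\]
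\end{itemize}
\end{lmm}

For $R\in\N$, let $\omega^R$ be the $R\Z^n$-periodic family that agrees with $\omega$ on $[-\frac R2,\frac R2)^n$. In the next lemma $R\geq C$, and we are in one of two settings:
\begin{itemize}
\item[(a)] $D$ is a convex domain of diameter at most $R$, continuous boundary values are fixed, and $\ms=0$;
\item[(b)] $D=\R^n/R\Z^n$, the environment is $\omega^R$, and $\ms=R^{-2}$.
\end{itemize}

\begin{lmm}[concentration]\label{Lmm:conc}
Let $w$ solve $F(D^2w,y)-\ms w=f_0$ in $D$, where $f_0$ is H\"older continuous and $\lvert f_0\rvert\leq C$. Let $J$ be a set of lattice points with $B_{3\varrho}(j)\subset D$, and set $X:=1+\max_{j\in J}[w]_{B_{2\varrho}(j)}$. Freeze the variables $\omega_j$, $j\notin J$, and take expectations and norms with respect to the others. Then
\[\|w(x)-\E w(x)\|_{L^q}\leq CqR\,\|X\|_{L^q}\qquad\forall x\in D,\ q\geq2.\]
\end{lmm}

\subsection{The cell problem}\label{Sec:cell}

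Let $\phi_R$ be the $R\Z^n$-periodic solution of
\[R^{-2}\phi_R=F(M+D^2\phi_R,y,\omega^R).\]
It gives an approximation of $\bar F(M)$ from a single sample of the medium.

\begin{thrm}[approximation of $\bar F$ and size of the correctors]\label{Thm:cell}
For every $M$ and $C\leq R\leq N$,
\[\|R^{-2}\phi_R-\bar F(M)\|_{L^\infty}\prec(1+\lvert M\rvert)R^{-1}.\]
Moreover, $(\mathrm C_1)$ holds.
\end{thrm}

\subsection{The convergence rate}\label{Sec:rate}

We can now state the main result.

\begin{thrm}[convergence rate]\label{Thm:rate}
For all $\eps\in(0,\frac13]$, the solutions of \eqref{ueps} and \eqref{u} satisfy \eqref{intro rate}.
\end{thrm}

The proof takes place at an intermediate scale. We may assume $\eps\leq c$. We set $N:=\eps^{-1}$, choose $\ell\in\eps\N$ comparable to $\eps^{1/(1+\gamma)}$, and put $\eta:=\eps/\ell$. Then $\eta$ is comparable to $\ell^\gamma$ and to $\eps^{\gamma/(1+\gamma)}$. We extend $u_\eps$ by $g$ outside $\Omega$ and write
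\[d(x):=\dist(x,\R^n\setminus\Omega),\qquad U:=\E u_\eps.\]

\begin{lmm}[upper bound]\label{Lmm:upper}
We have $u_\eps\leq u+\Y\eta$ in $\Omega$.
\end{lmm}

The lower bound needs three lemmas. The first says that, up to an additive constant, $u_\eps$ is almost independent of the nearby environment.

\begin{lmm}[decoupling]\label{Lmm:dec}
Let $d(z)\geq20\ell$ and $J:=\{j:\eps j\in B_{2\ell}(z)\}$. There is a bounded random continuous function $V$, depending only on $(\omega_j)_{j\notin J}$, such that
\[\osc_{B_\ell(z)}(u_\eps-V)\prec\eta\ell^2/d(z).\]
\end{lmm}

We call $(\mu,\tau,\bar A)$ \emph{admissible} if $\mu$ is a probability measure on $\partial B_\ell$, $\tau>0$, $\lambda I\leq\bar A\leq\Lambda I$, and
\[\int\xi\,d\mu=0,\qquad\int\xi\otimes\xi\,d\mu=2\tau\bar A.\]
Then $\tau$ is comparable to $\ell^2$. We set $\mathcal D_\mu w(z):=\tau^{-1}\int(w(z+\xi)-w(z))\,d\mu(\xi)$.

\begin{lmm}[mean value inequality]\label{Lmm:mean}
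For each $\lvert M\rvert\leq N$ there is an admissible triple such that
\[\mathcal D_\mu U(z)\leq\bar A:M-\bar F(M)+f(z)+L\eta\big(\lvert M\rvert+d(z)^{-1}\big)\qquad\text{whenever }d(z)\geq30\ell.\]
\end{lmm}

A Taylor expansion of $\mathcal D_\mu$ would involve third derivatives, which we do not control. The next lemma avoids them by means of a mollifier with heavy tails.

\begin{lmm}[positive deconvolution]\label{Lmm:deconv}
There are $h=C\ell$ and a smooth probability density $\rho_h\leq Ch(h+\lvert x\rvert)^{-n-1}$ with the following property. For each admissible triple there is a probability density $\rho^\mu\leq2\rho_h$ such that
\[\bar A:D^2(\rho_h*w)=\rho^\mu*\mathcal D_\mu w\qquad\text{for all bounded continuous }w.\]
\end{lmm}

\subsection{Discontinuous coefficients}\label{Sec:disc}

Since no constant depends on $K'$, the estimate passes to the setting of \cite{Spr24,SS14}. This includes random checkerboards.

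\begin{cor}[the rate for Cordes coefficients]\label{Cor:Cordes}
Let $F$ satisfy {\rm(F1)} and {\rm(F2)} and be merely measurable in $y$. Suppose that for some $\delta\in(0,1]$ every subgradient $A$ of $F(\cdot,y,\omega)$ satisfies $(n-1+\delta)\lvert A\rvert^2\leq(\tr A)^2$, which is automatic for $n=2$. Then \eqref{ueps} has a unique solution in $H^2(\Omega)$. It satisfies \eqref{intro rate} for a deterministic operator $\bar F$ that obeys {\rm(F1)} and does not depend on $\Omega,f,g$.
\end{cor}

\section{Optimality of the Exponent}\label{Sec:Opt}

\begin{thrm}[optimality]\label{Thm:opt}
Let $n\geq2$, $\gamma\in(0,1]$ and $\vartheta>\frac{\gamma}{1+\gamma}$. There are $F$ satisfying {\rm(F1)--(F3)} and $f\in C^{0,\gamma}(\overline{B_1})$ such that, for $\Omega=B_1$ and $g=0$,
\[\limsup_{\eps\searrow0}\ \eps^{-\vartheta}\|u_\eps-u\|_{L^\infty(\Omega)}=\infty\qquad\text{almost surely}.\]
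\end{thrm}

Fix $\sigma>0$ with $2\sigma<\frac1{1+\gamma}$ and $\frac\gamma{1+\gamma}+3\sigma<\vartheta$, and fix $k\geq4(n-1)/\sigma$. Let $T:=\mathrm{diag}(k^{-1},1,\dots,1)$ and $A_e:=T(I+(k-1)e\otimes e)T$, and define
\[H(M):=\max\Big\{\frac{\tr M}{n},\ \max_{\lvert e\rvert=1}\frac{A_e:M}{\tr A_e}\Big\}.\]
This operator is convex, positively homogeneous and uniformly elliptic, and $H(M+tI)=H(M)+t$. Since $(A_e)_{11}/\tr A_e\leq\frac{1}{k(n-1)}<\frac1n$, we have $H(M)=\frac1n\tr M$ near $e_1\otimes e_1$.

For $j\geq2$ let
\[t_j:=2^{-j},\qquad\eps_j:=e^{-1/t_j},\qquad R_j:=\eps_j^{-\frac{\gamma}{1+\gamma}-2\sigma},\qquad s_j:=t_j^2/100.\]
Independently for all $m\in\Z^n$ and $j\geq2$, let $\omega_{m,j}$ equal $1$ with probability $R_j^{-n}$ and $0$ otherwise. We call $m$ a \emph{$j$-defect} if $\omega_{m,j}=1$. Take a smooth $\zeta$ with $\chi_{B_{1/4}}\leq\zeta\leq\chi_{B_{1/2}}$ and put $a_j(y):=\sum_m\omega_{m,j}\zeta(y-m)$. Let $\Psi_j(t):=(1+t_j)t-\frac12t_j^2$. The operator in Theorem \ref{Thm:opt} is
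\begin{align}\label{example}
F(M,y,\omega):=\sup_{j\geq2}\Psi_j\big(H(M)+s_ja_j(y)\big).
\end{align}
It satisfies (F1)--(F3).

The mechanism is the following. At the corner $M=t_jI$, a controller can steer towards the $j$-defects and gains almost $R_j^{-1}$, far more than their density. We choose $f$ so that $D^2u$ equals $t_jI$ on thin slabs and lies mostly in the linear regime of $H$ between them. The homogenized equation collects the gain on every slab. For $\eps=\eps_j$, however, the slabs are much closer together than the defects, and the gain is lost.

\section{Collection of the Proofs}\label{Sec:Pfs}

\subsection{Proofs for Section \ref{Sec:Prelim}}

\begin{proof}[Proof of Lemma \ref{Lmm:step}]
Replace $w$ by $(w-p)(r\,\cdot)/(sr^2)$ and $F$ by $(F(M+s\,\cdot,r\,\cdot)-\bar F(M))/s$, and change $\bar F$ accordingly. We may then assume $r=s=1$, $p=0$ and $\bar F(0)=0$. By the Evans--Krylov theorem, solutions bounded by $1$ of convex equations $G(D^2w)=0$ in $B_1$, with $G(0)=0$ and ellipticity $\lambda,\Lambda$, are bounded in some $C^{2,\alpha_0}(B_{1/2})$. Fix $\theta$ and $C_1$ such that the Taylor polynomial of any such solution approximates it within $\theta^2/2$ on $B_\theta$ and is bounded by $C_1/2$ on $B_1$.

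If no $c_1$ works, there are counterexamples $F_i,\bar F_i,w_i$ with $c_1=1/i$. Let $v_{i,M'}$ be the solutions from the hypothesis. The function $w_i-v_{i,0}$ satisfies $\Pu^+\geq-1/i$ and $\Pu^-\leq1/i$, and $v_{i,0}\to0$ uniformly. By the H\"older estimate, along a subsequence $w_i\to w$ and $\bar F_i\to G$ locally uniformly.

Suppose a quadratic polynomial $\pi$ with Hessian $M'$ touches $w$ strictly from above. Then $w_i-\pi-v_{i,M'}$ has a local maximum for large $i$. At this point $-1/i\leq F_i(D^2w_i,y)\leq\bar F_i(M')$, so $G(M')\geq0$. Touching from below is symmetric, and hence $G(D^2w)=0$. Adding $o(1)\lvert y\rvert^2$ to the Taylor polynomial of $w$ gives a polynomial $p'$ with $\bar F_i(D^2p')=0$ that meets all requirements for large $i$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lmm:reg}]
Every ball of radius $r\geq1$ lies in a lattice ball of radius at most $Cr$. So $(\mathrm C_\beta)$ supplies the solutions required in Lemma \ref{Lmm:step}.

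(i) Fix $z\in B_{R/2}(y)$ and let $r_i:=\theta^iR/2$. Let $p_0$ be the best affine approximation of $w$ plus $Q_{tI}(\cdot-z)$, where $\bar F(tI)=0$. We apply Lemma \ref{Lmm:step} successively in the balls $B_{r_i}(z)$ with $Cs$ in place of $s$. This gives polynomials $p_i$ with $\bar F(D^2p_i)=0$, $\lvert w-p_i\rvert\leq Csr_i^2$ in $B_{r_i}(z)$, and $\lvert D^2p_i\rvert\leq Cs\log N$. By $(\mathrm C_\alpha)$, the next step is permitted as long as $r_i\geq r_*:=(C\Y\log N)^{1/\alpha}$. We stop at the first $r_i<r_*$, and may assume that $r_i\geq2$. Thus $[w]_{B_2(z)}\leq Csr_*^2\log N$, which proves the claim at $z$.

(ii) Fix $z\in B_{r/2}(j)$, and let $w:=Q_M+v$, $p_0:=Q_M$, $r_i:=\theta^ir/2$ and $S:=C\Y(1+\lvert M\rvert)$. We apply Lemma \ref{Lmm:step} in $B_{r_i}(z)$ with $s=S/r_i$. At each step the gradient of the polynomial at $z$ changes by at most $CS$, and its Hessian by at most $CS/r_i$. As long as $r_i\geq C\Y$, all matrices $M'$ involved satisfy $\lvert M'-M\rvert\leq CS/r_i\leq1+\lvert M\rvert$. Hence $(\mathrm C_1)$ permits the next step. At the final radius $r_i\in[2,C\Y]$, the function $v$ is within $Sr_i$ of $p_i-Q_M$. This polynomial has gradient at most $CS\log N$ at $z$ and Hessian at most $CS$. The claim follows.
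\end{proof}

\begin{proof}[Proof of Lemma \ref{Lmm:conc}]
Mollifying $F$ in $M$ preserves (F1)--(F3), up to a small change of $K$, and changes $w$ by a uniformly small amount. So we may assume that $D_MF$ is continuous. Let
\[A(y):=D_MF(D^2w(y),y),\qquad\mathcal L:=A:D^2-\ms.\]
Let $G_j$ solve $\mathcal LG_j=-\chi_{B_{2\varrho}(j)}$, with $G_j=0$ on $\partial D$ in case (a).

\emph{Step 1: changing one variable.} Let $w'$ be the solution after an arbitrary change of $\omega_j$, $j\in J$. We claim that
\begin{align}\label{sens}
w-w'\leq CXG_j\qquad\text{in }D.
\end{align}
Write $B^i:=B_{i\varrho}(j)$ and $W:=\max_{\overline{B^1}}(w-w')$. By convexity, $\mathcal L(w-w')\geq0$ outside $\overline{B^1}$. So we may assume $W>0$. Let $\psi$ equal $1$ on $\overline{B^1}$, solve $\mathcal L\psi=0$ elsewhere, and vanish on $\partial D$. Then $0\leq\psi\leq1$ and $w-w'\leq W\psi$.

By the maximum principle, $\ms\lvert w\rvert+\ms\lvert w'\rvert\leq C$. Thus $\ms\leq C/W$ and $\Pu^-(D^2w')\leq C$. Choose an affine $l$ with $\lvert w-l\rvert\leq X$ on $B^2$. Then $w'-l\geq\min_{\partial B^2}(w'-l)-C$ in $B^2$, and therefore
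\[W\leq\max_{\partial B^2}(w-w')+CX\leq W\max_{\partial B^2}\psi+CX.\]
So $\min_{\partial B^2}(1-\psi)\leq CX/W$. Harnack's inequality for $1-\psi$ in the connected set $B^3\setminus\overline{B^1}$ gives $1-\psi\leq CX/W$ on all of $\partial B^2$.

Let $g_1:=\min_{\overline{B^1}}G_j$ and $g_2:=\min_{\partial B^2}G_j$. Since $G_j\geq g_1\psi$, we have $g_2\geq(1-CX/W)g_1$. For small $c$, the function
\[g_2+\Big(c-\frac{\ms g_2}{2n\lambda}\Big)(4\varrho^2-\lvert y-j\rvert^2)\]
satisfies $\mathcal L\geq-1$ in $B^2$, so it lies below $G_j$ there. Hence
\[g_1\geq(1-C\ms)g_2+c\geq(1-CX/W)g_1+c,\]
that is, $W\leq CXg_1$. Now $w-w'\leq W\psi\leq(W/g_1)G_j$ gives \eqref{sens}.

\emph{Step 2: an $\ell^2$-bound.} Let $b_j\geq0$ and $G:=\sum_{j\in J}b_jG_j$. We claim that
\[\max G\leq CR\,\Big\|\sum_jb_j\chi_{B_{2\varrho}(j)}\Big\|_{L^n(D)}\leq CR\|b\|_{\ell^n}\leq CR\|b\|_{\ell^2}.\]
In case (a), the first inequality is the ABP inequality. In case (b), lift $G$ to $\R^n$ and let $x_0$ be a maximum point. For small $c$, the function $G(x_0)(1-c+cR^{-2}\lvert y-x_0\rvert^2)$ satisfies $\mathcal L\leq0$ in $B_R(x_0)$ and dominates $G$ on the boundary. The ABP inequality for the difference, evaluated at $x_0$, proves the claim. By duality, $\sum_jG_j(x)^2\leq CR^2$.

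\emph{Step 3.} We use the following consequence of \cite[Theorems 2 and 4]{BBLM05}. Let $Z$ be a function of finitely many independent variables $\omega_j$, and suppose that any change of $\omega_j$ decreases $Z$ by at most $b_j(\omega)\geq0$. Then $\|Z-\E Z\|_{L^q}\leq Cq\|(\sum_jb_j^2)^{1/2}\|_{L^q}$ for $q\geq2$. By Steps 1 and 2, this applies to $Z=w(x)$ with $(\sum_jb_j^2)^{1/2}\leq CRX$.
\end{proof}

\subsection{Proofs for Section \ref{Sec:cell}}

\begin{proof}[Proof of Theorem \ref{Thm:cell}]
Replacing $F$ by $t^{-1}F(M+t\,\cdot,y)$ with $t=1+\lvert M\rvert$, we may assume $M=0$. We may also take $N=R$. Then $\lvert\phi_R\rvert\leq CR^2$. On each ball of radius $R/4$, the coefficients generated by $\omega^R$ have the same law as those generated by $\omega$. Lemma \ref{Lmm:reg}(i) therefore gives $\max_j[\phi_R]_{B_{2\varrho}(j)}\prec1$.

The number $m_R:=R^{-2}\E\phi_R(j)$ does not depend on $j\in\Z^n$. By Lemma \ref{Lmm:conc}, $\max_j\lvert\phi_R(j)-R^2m_R\rvert\prec R$. On each unit cube, $\phi_R$ is within $\Y$ of an affine function, and this function is controlled by its values at the vertices. Hence
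\begin{align}\label{fluct}
\|R^{-2}\phi_R-m_R\|_{L^\infty}\prec R^{-1}.
\end{align}

In $B_{R/4}$, the functions $\phi_R$ and $\phi_{2R}$ solve equations with the same operator. With positive probability, the left-hand side of \eqref{fluct} is at most $L/R$ for both of them. Then \eqref{comp} gives $\lvert m_R-m_{2R}\rvert\leq C(\log R)^C/R$. Comparing $\phi_R$ in the same way with the corrector from Theorem \ref{Thm:AS} shows that $m_R\to\bar F(0)$. Summing over the scales $2^iR$, we find $\lvert m_R-\bar F(0)\rvert\leq C(\log R)^C/R$. Together with \eqref{fluct}, this is the first claim.

Finally, let $R=4r$ and $B=B_r(0)$. The function $\phi_R-R^2\bar F(0)$ is bounded by $\Y R$ and solves the equation in \eqref{corr} up to an error $\Y/R$. By comparison, $\|v_{0,B}\|_{L^\infty}\prec r$. By stationarity, $(\mathrm C_1)$ follows.
\end{proof}

\subsection{Proofs for Section \ref{Sec:rate}}

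By (F2), we may translate $\Omega$ by a vector in $\eps\Z^n$ so that it lies in $B_C$. We first record some a priori bounds. By convexity, for each $x\in\Omega$ there is an affine function $l_x$ with
\[\lvert\nabla l_x\rvert=1,\qquad d\leq l_x\leq\diam\Omega\ \text{ in }\Omega,\qquad l_x(x)=d(x).\]
The barriers $g\pm C(2l_x\diam\Omega-l_x^2)$ and interior estimates for \eqref{u} give
\begin{align}\label{bdry}
\lvert u_\eps-g\rvert+\lvert u-g\rvert\leq Cd,\qquad\lvert\nabla u\rvert\leq C,\qquad\lvert D^2u\rvert\leq C/d.
\end{align}
We apply Lemma \ref{Lmm:reg}(i) to $\eps^{-2}u_\eps(\eps\,\cdot)$ with $R=d(x)/\eps$ and $s=C/d(x)$. This shows that $\tilde u_\eps:=u_\eps*\fhi_\eps$ satisfies
\begin{align}\label{C11}
\eps^{-2}\lvert u_\eps-\tilde u_\eps\rvert+\lvert D^2\tilde u_\eps\rvert\leq\Y/d\qquad\text{where }d\geq8\eps.
\end{align}
Interpolation between \eqref{bdry} and \eqref{C11} gives $\lvert\nabla\tilde u_\eps\rvert\leq\Y$ on the convex set $\{d\geq16\eps\}$. Outside this set $\lvert u_\eps-g\rvert\leq C\eps$, so
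\begin{align}\label{Lip}
\lvert u_\eps(x)-u_\eps(x')\rvert\leq\Y(\lvert x-x'\rvert+\eps)\qquad\forall x,x'\in\R^n.
\end{align}
We shall also use the following observation, for $\kappa>0$ and $w\in C^2$:
\begin{align}\label{log}
\text{if }w-\kappa\log d\text{ has a local maximum at }x,\text{ then }D^2w(x)\leq-\kappa\frac{\nabla l_x\otimes\nabla l_x}{d(x)^2}.
\end{align}
Indeed, $w-\kappa\log l_x$ then also has a local maximum at $x$.

\begin{proof}[Proof of Lemma \ref{Lmm:upper}]
For $d(z)>8\ell$, let $M_z:=D^2u(z)$ and $v_z:=\eps^2v_{M_z,B}(\frac{\cdot}{\eps})$. Here $B$ is the lattice ball of radius $4\ell/\eps$ centered at $\lfloor z/\eps\rfloor$. Write $\tilde v_z:=v_z*\fhi_\eps$ and $e_z:=v_z-\tilde v_z$. By Theorem \ref{Thm:cell} and Lemma \ref{Lmm:reg}(ii), with $S_z:=\Y/d(z)$, we have in $B_\ell(z)$
\begin{align}\label{vz}
\lvert v_z\rvert\leq S_z\eps\ell,\qquad\lvert\nabla\tilde v_z\rvert\leq S_z\eps,\qquad\lvert D^2\tilde v_z\rvert\leq S_z,\qquad\lvert e_z\rvert\leq S_z\eps^2.
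\end{align}
Let $t_z:=\eta/(2S_z\eps^2)$, so that $2t_z\lvert e_z\rvert\leq\eta$. For $d(x)>9\ell$ define
\[\psi(x):=\int\fhi_\ell(x-z)\big[u(z)+v_z(x)-t_ze_z(x)^2\big]\,dz.\]
The quadratic term is a Bernstein-type correction that will absorb $\nabla e_z$, on which we have no bound.

Fix $x$, and let $X\mapsto A:X+b$ be any affine minorant of $F(\cdot,x/\eps)$. Then $\lambda I\leq A\leq\Lambda I$ and $b\leq K$. Since $F(M_z+D^2v_z,x/\eps)=f(z)$, we have
\[\Gamma_z:=f(z)-A:(M_z+D^2v_z)-b\geq0.\]
By \eqref{vz}, $\lvert A:D^2e_z\rvert\leq\Gamma_z+\lvert b\rvert+CS_z$. Therefore
\[A:\big(M_z+D^2(v_z-t_ze_z^2)\big)+b\leq f(z)-2\lambda t_z\lvert\nabla e_z\rvert^2+\eta(\lvert b\rvert+CS_z).\]
In $A:D^2\psi$, we let both derivatives of $u*\fhi_\ell$ fall on $u$. The integrand then has two further terms, in which derivatives fall on $\fhi_\ell$. Their sum is at most
\begin{multline*}
C\lvert D^2\fhi_\ell\rvert S_z\eps\ell+C\lvert\nabla\fhi_\ell\rvert(S_z\eps+\lvert\nabla e_z\rvert)\\
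\leq2\lambda t_z\fhi_\ell\lvert\nabla e_z\rvert^2+CS_z\Big(\eps\ell\lvert D^2\fhi_\ell\rvert+\eps\lvert\nabla\fhi_\ell\rvert+\frac{\eps^2}{\eta}\frac{\lvert\nabla\fhi_\ell\rvert^2}{\fhi_\ell}\Big).
\end{multline*}
The last bracket has integral at most $C\eta$, and $\lvert f(z)-f(x)\rvert\leq C\eta$. Integrating in $z$, we obtain
\[A:D^2\psi(x)+b\leq f(x)+\Y\eta/d(x)+\eta\lvert b\rvert.\]
Let $\hat\psi:=\psi/(1+\eta)$. Since $b+\lvert b\rvert\leq2K$, we get $A:D^2\hat\psi+b\leq f+\Y\eta/d$. Taking the supremum over all minorants gives $F(D^2\hat\psi,x/\eps)\leq f+\Y\eta/d$.

Thus $\Pu^+(D^2(u_\eps-\hat\psi))\geq-\Y\eta/d$. By \eqref{log}, with $\kappa=C\Y\eta$, the function $u_\eps-\hat\psi-\kappa\log(d/\ell)$ has no local maximum in $\{d>10\ell\}$. We also have $\lvert\hat\psi-u\rvert\leq\Y\eta$, and $\lvert u_\eps-u\rvert\leq C\ell$ where $d\leq10\ell$. The claim follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lmm:dec}]
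Write $B^i:=B_{i\ell}(z)$, and call $(\omega_j)_{j\notin J}$ the exterior variables. They determine the coefficients outside $B^4$.

\emph{Step 1: definition of $V$.} For $b\in C(\partial B^8)$, let $S_\omega b$ solve the equation in \eqref{ueps} in $B^8$ with boundary values $b$. Let $\bar Sb$ be its average over $(\omega_j)_{j\in J}$. Let $\mathcal Tb$ solve the same equation in $\Omega\setminus\overline{B^4}$, with values $g$ on $\partial\Omega$ and $\bar Sb$ on $\partial B^4$.

The concave barrier $1-(\lvert x-z\rvert-4\ell)/\diam\Omega$ shows that $b\mapsto\mathcal Tb|_{\partial B^8}$ is a contraction in the maximum norm. Let $b$ be its fixed point, and set $V:=\bar Sb$ in $\overline{B^4}$ and $V:=\mathcal Tb$ elsewhere. Then $V$ depends only on the exterior variables. The paraboloids $\pm C(1+(\diam\Omega)^2-\lvert x-z\rvert^2)$ are barriers for every $\omega$, so $\lvert V\rvert\leq C$.

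\emph{Step 2: concentration.} Let $\Theta:=1+\ell^{-2}[V]_{\partial B^8}\leq C\ell^{-2}$, which also depends only on the exterior variables. By comparison, $[S_\omega b]_{B^8}\leq C\Theta\ell^2$. After rescaling, Lemma \ref{Lmm:reg}(i) shows that Lemma \ref{Lmm:conc} applies to $S_\omega b$ with $R=16\ell/\eps$ and $X\leq\Y\Theta$. Dividing by $\Theta$ and integrating over the exterior variables gives $\lvert S_\omega b-V\rvert(x)/\Theta\prec\eps\ell$ for each $x\in\overline{B^4}$. By the H\"older estimate and a net with $N^C$ points,
\[Z:=\max_{\overline{B^4}}\lvert S_\omega b-V\rvert\leq\Y\eta\ell^2\Theta.\]
In $B^8\setminus\overline{B^4}$, the functions $S_\omega b$ and $V$ solve the same equation, and they agree on $\partial B^8$. So $\lvert S_\omega b-V\rvert\leq Z$ in all of $B^8$.

\emph{Step 3: comparison with $u_\eps$.} The function $w:=u_\eps-V$ satisfies $\Pu^-\leq0\leq\Pu^+$ in $\Omega\setminus\overline{B^4}$ and vanishes on $\partial\Omega$. In $B^8$ it is within $Z$ of $u_\eps-S_\omega b$. The latter satisfies the same inequalities in $B^8$ and equals $w$ on $\partial B^8$. Let $m:=\max_{\partial B^8}\lvert w\rvert$, and suppose that $w$ takes the value $m$ on $\partial B^8$; the other case is symmetric. The maximum principle gives $w\leq m+Z$ in $\Omega$. Harnack's inequality for $m+Z-w$ in $B^{16}\setminus\overline{B^4}$ gives $m+Z-w\leq CZ$ on $\partial B^8$. Hence
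\[\osc_{B^8}w\leq CZ\leq\Y\eta\ell^2\Theta.\]
By \eqref{C11}, $[u_\eps]_{B^8}\leq\Y\ell^2/d(z)$. So $\Theta\leq\Y/d(z)+\Y\eta\Theta$. If $\Y\eta\leq\frac12$, then $\Theta\leq2\Y/d(z)$ and the claim follows. Otherwise, $\osc w\leq C\leq C(2\Y\eta)^{1+2/\gamma}\leq C\Y^{1+2/\gamma}\eta\ell^2$, and the claim follows again.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lmm:mean}]
First let $z\in\eps\Z^n$ with $d(z)\geq20\ell$. Let $v:=\eps^2v_{M,B}(\frac{\cdot}{\eps})$ with $B=B_{\ell/\eps}(z/\eps)$, and put $w:=Q_M(\cdot-z)+v$. Let $A(x)$ be the gradient at $D^2w(x)$ of the mollification of $F(\cdot,x/\eps)$ at scale $\eta$. Then $A$ is continuous in $B_\ell(z)$, $\lambda I\leq A\leq\Lambda I$, and by convexity
\begin{align}\label{lin}
A:D^2(u_\eps-w)\leq f(z)-\bar F(M)+C\eta\qquad\text{in }B_\ell(z).
\end{align}
Let $\mu_\omega$ be the harmonic measure of $A:D^2$ in $B_\ell(z)$ with pole $z$, translated to $\partial B_\ell$. Let $\tau_\omega$ be the value at $z$ of the solution of $A:D^2\psi=-1$ with zero boundary values. If $A:D^2\psi\leq t$ for a constant $t$, the maximum principle gives
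\begin{align}\label{mv}
\int(\psi(z+\xi)-\psi(z))\,d\mu_\omega\leq t\tau_\omega.
\end{align}
Set $\mu:=\E\mu_\omega$, $\tau:=\E\tau_\omega$ and $\bar A:=(2\tau)^{-1}\int\xi\otimes\xi\,d\mu$. By stationarity, these do not depend on $z$. Applying \eqref{mv} to $\pm\,e\cdot(x-z)$ and $\pm(e\cdot(x-z))^2$ shows that the triple is admissible.

By \eqref{lin} and \eqref{mv},
\[\int(u_\eps(z+\xi)-u_\eps(z))\,d\mu_\omega\leq\int Q_M\,d\mu_\omega+\lvert v(z)\rvert+\tau_\omega(f(z)-\bar F(M)+C\eta).\]
Theorem \ref{Thm:cell} gives $\E\lvert v(z)\rvert\leq L(1+\lvert M\rvert)\eta\ell^2$. The measure $\mu_\omega$ depends only on $(\omega_j)_{j\in J}$, so it is independent of the function $V$ from Lemma \ref{Lmm:dec}. Hence
\[\E\int(V(z+\xi)-V(z))\,d\mu_\omega=\tau\,\mathcal D_\mu(\E V)(z).\]
Replacing $V$ by $u_\eps$ changes each side by at most $L\eta\ell^2/d(z)$. Dividing by $\tau$ proves the claim for $z\in\eps\Z^n$.

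By \eqref{C11}, near $z$ the function $U$ is within $L\eps^2/d(z)$ of a function with Hessian at most $L/d(z)$. So moving $z$ by at most $\sqrt n\,\eps$ changes $\tau\mathcal D_\mu U(z)$ by at most $L\eps\ell/d(z)=L\eta\ell^2/d(z)$. This proves the claim for general $z$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lmm:deconv}]
Let $\chi$ be a Schwartz probability density whose Fourier transform is supported in $B_1$; a suitable square has this property. Define $\rho_h$ by $\hat\rho_h(k):=e^{-h\lvert k\rvert}\hat\chi(hk)$. It is the convolution of a Poisson kernel with a dilate of $\chi$, and is therefore comparable to $h(h+\lvert x\rvert)^{-n-1}$.

The symbol of $\mathcal D_\mu$ is $-\bar Ak\cdot k+r(k)$, where
\[r(k):=\tau^{-1}\int\big(e^{ik\cdot\xi}-1-ik\cdot\xi+\tfrac12(k\cdot\xi)^2\big)\,d\mu.\]
For $\lvert k\rvert\leq1/\ell$ and each multi-index $\nu$, we have $\lvert\partial^\nu r\rvert\leq C_\nu\ell\lvert k\rvert^{3-\lvert\nu\rvert}$. Hence, for $0<\lvert k\rvert\leq c/\ell$,
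\[m(k):=\frac{\bar Ak\cdot k}{\bar Ak\cdot k-r(k)}\qquad\text{satisfies}\qquad\lvert\partial^\nu(m-1)\rvert\leq C_\nu\ell\lvert k\rvert^{1-\lvert\nu\rvert}.\]
For $h\geq\ell/c$, define $\rho^\mu$ by $\widehat{\rho^\mu}:=m\hat\rho_h$. It is real, because $m(-k)=\overline{m(k)}$.

The function $(m-1)\hat\rho_h$ is supported in $\{\lvert k\rvert\leq1/h\}$ and obeys the same derivative bounds as $m-1$. We split it into dyadic shells and integrate by parts $n+2$ times on each. This gives
\[\lvert\rho^\mu-\rho_h\rvert(x)\leq C\ell\sum_{2^i\leq2/h}\frac{2^{i(n+1)}}{(1+2^i\lvert x\rvert)^{n+2}}\leq\frac{C\ell}{(h+\lvert x\rvert)^{n+1}}\leq\frac{C\ell}{h}\rho_h(x).\]
If $h/\ell$ is a large constant, then $0\leq\rho^\mu\leq2\rho_h$. Also $\int\rho^\mu=1$, since $m(k)\to1$ as $k\to0$. Both sides of the asserted identity are convolutions with integrable kernels, and these kernels have the same Fourier transform.
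\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:rate}]
In view of Lemma \ref{Lmm:upper}, it suffices to show that $\|u_\eps-U\|_{L^\infty}\prec\eta$ and $u-U\leq L\eta$.

\emph{Step 1: fluctuations.} Let $J:=\{j:d(\eps j)\geq\ell\}$. Changing the variables $\omega_j$, $j\notin J$, does not affect the equation in $\{d>2\ell\}$. By \eqref{bdry} and comparison, it changes $u_\eps$ by at most $C\ell$. For the remaining variables, we apply Lemma \ref{Lmm:conc} to $\eps^{-2}u_\eps(\eps\,\cdot)$ with $R=C/\eps$. By \eqref{C11}, $X\leq\Y/\ell$. Hence $\lvert u_\eps(x)-U(x)\rvert\prec\ell+\eps/\ell\leq C\eta$ for each $x$. By \eqref{Lip} and an $\eps$-net, $\|u_\eps-U\|_{L^\infty}\prec\eta$.

\emph{Step 2: the mean.} Let $U_h:=\rho_h*U$. By \eqref{Lip} and the boundedness of $U$, we have $\lvert U-U_h\rvert\leq L\ell$. Let $\kappa\geq60\ell$, to be chosen below, and suppose that $u-U_h-\kappa\log(d/\kappa)$ has a local maximum at a point $x$ with $d_0:=d(x)>\kappa$. Put
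\[M:=D^2u(x)+\kappa d_0^{-2}\,\nabla l_x\otimes\nabla l_x.\]
By \eqref{log}, \eqref{bdry} and ellipticity,
\begin{align}\label{touch}
M\leq D^2U_h(x),\qquad\lvert M\rvert\leq C/d_0,\qquad\bar F(M)\geq f(x)+\lambda\kappa/d_0^2,
\end{align}
where $C$ does not depend on $\kappa$. Take the triple from Lemma \ref{Lmm:mean} for this $M$.

Let $\Sigma:=\{z\in\R^n:\dist(z,\partial\Omega)<30\ell\}$. By \eqref{bdry}, $\lvert\mathcal D_\mu U\rvert\leq C/\ell$ on $\Sigma$. Outside $\Omega\cup\Sigma$ we have $\mathcal D_\mu U=\mathcal D_\mu g$, which is bounded. Therefore $\mathcal D_\mu U\leq\bar A:M-\bar F(M)+f(x)+E$ on $\R^n$, where
\[E(z):=\begin{cases}C\min\{\lvert x-z\rvert,1\}^\gamma+L\eta\,(d_0^{-1}+d(z)^{-1})&\text{if }d(z)\geq30\ell,\\[2pt]Cd_0^{-1}+C\ell^{-1}\chi_\Sigma(z)&\text{otherwise.}\end{cases}\]

We now integrate $E$ against $\rho_h(x-\cdot)$. The boundary of a convex set has area at most $Cs^{n-1}$ in any ball of radius $s$. So if such a surface has distance at least $d_0/2$ from $x$, the integral of $\rho_h(x-\cdot)$ over it is at most $Ch/d_0^2$. This applies to the relevant level sets of the signed distance to $\partial\Omega$. The coarea formula gives
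\[\int_\Sigma\rho_h(x-z)\,dz\leq\frac{Ch\ell}{d_0^2},\qquad\int_{\{d\geq30\ell\}}\frac{\rho_h(x-z)}{d(z)}\,dz\leq\frac{2}{d_0}+\frac{Lh}{d_0^2}.\]
In addition, $\int_{\{d<30\ell\}}\rho_h(x-z)\,dz\leq Ch/d_0$ and $\int\rho_h(y)\min\{\lvert y\rvert,1\}^\gamma\,dy\leq L\ell^\gamma$. Altogether, $\rho_h*E(x)\leq L\eta/d_0^2$. Lemma \ref{Lmm:deconv} and \eqref{touch} now yield
\[\bar A:M\leq\bar A:D^2U_h(x)=\rho^\mu*\mathcal D_\mu U(x)\leq\bar A:M-\frac{\lambda\kappa}{d_0^2}+\frac{L\eta}{d_0^2}.\]
Here $L$ does not depend on $\kappa$. So this is impossible if $\kappa=L_1\eta$ with a sufficiently large $L_1\leq C(\log N)^C$.

For this $\kappa$, the maximum over $\{d\geq\kappa\}$, if that set is nonempty, is attained where $d=\kappa$. By \eqref{bdry}, $\lvert u-U\rvert\leq C\kappa$ wherever $d\leq\kappa$. We conclude that $u-U\leq C\kappa\log N+L\ell\leq L\eta$ in $\Omega$.
\end{proof}

\subsection{Proofs for Section \ref{Sec:disc}}

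\begin{proof}[Proof of Corollary \ref{Cor:Cordes}]
The matrices $\lambda I\leq A\leq\Lambda I$ that satisfy the Cordes inequality form a convex set $\mathcal K$. Hence $F(M,y)-F(M',y)=A:(M-M')$ for some $A\in\mathcal K$. Write $M^\circ$ for the trace-free part of $M$. The equation in \eqref{ueps} is then equivalent to $\Delta u_\eps=\Phi((D^2u_\eps)^\circ,x)$, where $\Phi$ is Lipschitz in its first argument with constant $(n(1-\delta)/(n-1+\delta))^{1/2}$. The Miranda--Talenti inequality gives $\|(D^2w)^\circ\|_{L^2}^2\leq(1-\frac1n)\|\Delta w\|_{L^2}^2$ on $H^2(\Omega)\cap H^1_0(\Omega)$. As in Campanato's method (see \cite{ST26}), the contraction principle yields a unique solution in $H^2(\Omega)$.

Let $F^s:=F*\fhi_s$, with convolution in $y$ and $s\leq1$. It satisfies (F1)--(F3) with $\varrho+1$ in place of $\varrho$, and its increments are again given by matrices in $\mathcal K$. Its classical solution $u^s_\eps$ lies in $H^2(\Omega)$. Indeed, the solutions with data $g$ on smooth convex subdomains exhausting $\Omega$ are in $H^2$ by \cite{Win09}. They are uniformly bounded in $H^2$ by the linear estimate \cite[Theorem 3]{SS13}, and they converge to $u_\eps^s$ by \eqref{bdry}. The same linear estimate and dominated convergence give
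\[\|u^s_\eps-u_\eps\|_{H^2(\Omega)}\leq C_\delta\big\|(F^s-F)(D^2u_\eps,\tfrac{\cdot}{\eps})\big\|_{L^2(\Omega)}\to0\qquad\text{as }s\searrow0.\]
Along a subsequence, the effective operators of $F^s$ converge locally uniformly to some $\bar F$. The homogenized solutions then converge uniformly. Theorem \ref{Thm:rate} and Fatou's lemma complete the proof.
\end{proof}

\subsection{Proofs for Section \ref{Sec:Opt}}

\begin{proof}[Proof of Theorem \ref{Thm:opt}]
Here constants may also depend on $\sigma$ and $k$. Let $j$ be large, write $\eps=\eps_j$ and $R=R_j\leq\eps^{-1}$, and set
\[r=r_j:=\eps^{\frac1{1+\gamma}-\sigma},\qquad b=b_j:=r^\gamma,\qquad\bar a:=\eps^{\sigma/3}R^{-1}.\]
Note that $t_j=\lvert\log\eps\rvert^{-1}$, $\eps/r\leq\eps^\sigma b$ and $r/(\eps R)=\eps^\sigma$.

\emph{Step 1: only one branch of $F$ matters.} We claim that
\begin{align}\label{branch}
H(M)+s_ja_j(y)\leq t,\quad\lvert t-t_j\rvert\leq t_j/8\qquad\Longrightarrow\qquad F(M,y)\leq\Psi_j(t).
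\end{align}
For $i\neq j$, the $i$-th term in \eqref{example} is at most $\Psi_i(t)+2s_i$. Moreover,
\[\Psi_j(t)-\Psi_i(t)=\tfrac12(t_j-t_i)(2t-t_i-t_j)\geq\tfrac1{16}\max\{t_i,t_j\}^2\geq2s_i.\]

\emph{Step 2: the gain at the corner.} Let $\bar H_j$ be the effective operator of $H+s_ja_j$. By \eqref{comp}, $\bar F\geq\Psi_j\circ\bar H_j$ and $\bar H_j\geq H$. Also $\bar H_j(t_jI)=t_j+\bar H_j(0)$. We claim that $\bar H_j(0)\geq\bar a$.

Let $\beta:=1+\frac{n-1}{k}\leq1+\frac\sigma4$ and $R':=R/t_j$. We use a modification of Pucci's radial solution \cite{Puc66}. Define a decreasing function $\phi$ on $[0,R']$ by $\phi(0)=0$ and
\[\phi'(s)=-c\,s_j\,s\big(\max\{s,\tfrac14\}^{-\beta}-(R')^{-\beta}\big).\]
The expression $k\phi''+(n-1)\phi'/s$ equals $cs_j(k+n-1)(R')^{-\beta}$ for $s>\frac14$. For $s<\frac14$ it is smaller than this by at most $Ccs_j$. For small $c$ and a $j$-defect $m$, the function $w=\phi(\lvert T^{-1}(y-m)\rvert)$ therefore satisfies
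\begin{align}\label{sub}
H(D^2w)+s_ja_j\geq c's_j(R')^{-\beta}
\end{align}
where $\lvert T^{-1}(y-m)\rvert<R'$.

Let $R''$ be an integer comparable to $\eps^{-C}$, with $C$ large. With probability at least $1-\eps^{-C'}\exp(-ct_j^{-n})$, each $y\in B_{R''}$ has a $j$-defect $m$ with $\lvert T^{-1}(y-m)\rvert<R'$. Then $w(y):=\phi(\min_m\lvert T^{-1}(y-m)\rvert)$ is locally a maximum of the functions above. It satisfies \eqref{sub} in $B_{R''}$ in the viscosity sense, and $\lvert w\rvert\leq CR'$. By \eqref{comp} and Theorem \ref{Thm:AS}, whose constants are uniform in $j$,
\[\bar H_j(0)\geq c's_j(R')^{-\beta}-C(R'')^{-\alpha}-CR'(R'')^{-2}\geq ct_j^4\eps^{\sigma/4}R^{-1}\geq\bar a.\]

\emph{Step 3: the data.} Let $\kappa>0$ be a small constant, fixed in Step 4. Let $\nu:\R\to[0,1]$ be smooth and $1$-periodic, with $\nu=0$ within distance $\kappa$ of $\Z$ and $\nu=1$ beyond distance $2\kappa$. Define $\Phi$ by $\Phi''=\nu$ and $\Phi(0)=\Phi'(0)=0$. Let $\zeta_0$ be a smooth cutoff supported in $B_{1/4}$ and equal to $1$ on $B_{1/8}$. With $x^j:=t_je_1$ and $j_0$ large, set
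\[u(x):=\sum_{j\geq j_0}\zeta_0\Big(\frac{x-x^j}{t_j}\Big)\Big[\frac{t_j}{2}\lvert x-x^j\rvert^2+b_jr_j^2\,\Phi\Big(\frac{x_1-t_j}{r_j}\Big)\Big].\]
The terms have disjoint supports in $B_1$ and are uniformly bounded in $C^{2,\gamma}$. So $f:=\bar F(D^2u)$ belongs to $C^{0,\gamma}$, and $u$ solves \eqref{u} with $g=0$.

Write $\xi:=(x_1-t_j)/r$. In $B:=B_{t_j/8}(x^j)$ we have $D^2u=t_jI+P(x)$ with $P:=b\nu(\xi)\,e_1\otimes e_1$. Let $E$ and $E'$ be the sets where $\dist(\xi,\Z)$ is at most $\kappa$ and $2\kappa$, respectively. By Step 2,
\begin{align}\label{f lower}
f\geq\Psi_j\big(t_j+H(P)+\bar a\chi_E\big)\qquad\text{in }B.
\end{align}
The function $G(X,x):=H(P(x)+X)-H(P(x))$ is convex in $X$ and vanishes at $X=0$. It satisfies $G(X,x)\leq H(X)$, and $G(X,x)=\frac1n\tr X$ if $x\notin E'$ and $\lvert X\rvert\leq cb$.

\emph{Step 4: a barrier for one defect.} Let $p\in\eps\Z^n$, $s:=\lvert x-p\rvert$, $e:=(x-p)/s$ and $s_*:=C_3r$. Define $\phi$ by $\phi(\eps R)=0$ and
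\[\phi'(s)=-s\,h(s),\qquad h(s):=\min\{1,\ \eps s^{-1},\ \eps s_*^{1/2}s^{-3/2}\}.\]
The Hessian of $\phi(s)$ is $-I$ for $s<\eps$, is $-h(I-e\otimes e)$ for $\eps<s<s_*$, and is $-h(I-\frac32e\otimes e)$ for $s>s_*$.

Let $\tilde h$ be $\eps s_*^{1/2}s^{-3/2}$ multiplied by a smooth cutoff in $s/s_*$ that vanishes for $s\leq s_*/2$ and equals $1$ for $s\geq s_*$. Let $\chi_1$ be smooth and $1$-periodic, with $\chi_1''\leq-C_2$ within distance $2\kappa$ of $\Z$ and $-2C_2\leq\chi_1''\leq CC_2\kappa$ everywhere. The Hessian $X$ of $w_p:=\phi(s)+r^2\chi_1(\xi)\tilde h(s)$ satisfies
\[\big\lvert X-D^2\phi-\chi_1''(\xi)\,\tilde h\,e_1\otimes e_1\big\rvert\leq CC_2h/C_3.\]
We choose $C_2$ large, then $\kappa$ small, then $C_3$ large. This gives the following, almost everywhere.
\begin{itemize}
\item For $s<\eps$, we have $H(X)=-1$.
\item For $\eps<s<s_*$, we have $H(X)\leq(-c+CC_2\kappa+CC_2/C_3)h\leq0$.
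\item For $s>s_*$ and $x\in E'$, we have $H(X)\leq(\frac12-cC_2+CC_2/C_3)h\leq0$.
\item For $s>s_*$ and $x\notin E'$, we have $\tr X\leq(\frac32-n+CC_2\kappa+CC_2/C_3)h\leq0$ and $\lvert X\rvert\leq C\eps/r\leq C\eps^\sigma b$.
\end{itemize}
With $m_j:=t_j^{-2}$, it follows that $m_j^{-1}G(m_jX,x)\leq-\chi_{B_\eps(p)}$.

Multiply $w_p$ by a smooth cutoff in $s/(\eps R)$ that equals $1$ for $s\leq\eps R$ and vanishes for $s\geq2\eps R$, and call the result $W_p$. Let $a_0:=h(\eps R)=C\eps^{\sigma/2}R^{-1}$. Then $\lvert W_p\rvert\leq Ca_0$, and $\lvert D^2W_p\rvert\leq Ca_0$ for $s\geq\eps R$. Thus
\begin{align}\label{one defect}
m_j^{-1}G(m_jD^2W_p,x)\leq-\chi_{B_\eps(p)}+Ca_0\chi_{B_{2\eps R}(p)}.
\end{align}

\emph{Step 5: conclusion.} The number of $j$-defects in a ball of radius $3R$ is binomial with bounded mean. Except on an event of probability at most $\eps^{-C}e^{-m_j}$, each point of $B$ therefore lies in at most $m_j$ of the balls $B_{2\eps R}(p)$ with $p/\eps$ a $j$-defect. These probabilities are summable in $j$, so almost surely this holds for all large $j$. Let $W$ be the sum of the corresponding $W_p$. By convexity of $G$ and \eqref{one defect},
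\[G(D^2W,x)+a_j(x/\eps)\leq Cm_ja_0,\qquad\lvert W\rvert\leq Cm_ja_0\qquad\text{in }B.\]
Note that $m_ja_0=o(t_j^2\bar a)$ as $j\to\infty$.

Let $\chi_2$ be smooth and $1$-periodic, with $\chi_2''\leq-C_4$ beyond distance $\kappa$ from $\Z$. Put $Z:=c_0\bar a\,(\lvert x-x^j\rvert^2+r^2\chi_2(\xi))$. For $C_4$ large and then $c_0$ small, $H(D^2Z)\leq-c_0\bar a$ outside $E$ and $H(D^2Z)\leq\bar a/2$ on $E$. Since $H$ is subadditive, the $C^{1,1}$ function $\psi:=u+W+Z$ satisfies
\[H(D^2\psi)+s_ja_j(x/\eps)\leq t_j+H(P)+\bar a\chi_E\qquad\text{a.e. in }B.\]
The right-hand side is within $t_j/8$ of $t_j$. By \eqref{branch} and \eqref{f lower}, $F(D^2\psi,x/\eps)\leq f$ a.e.\ in $B$. Hence $\psi-u_\eps$ attains its minimum on $\partial B$. Comparing this minimum with the value at $x^j$, we obtain for large $j$
\[2\|u_\eps-u\|_{L^\infty(B)}\geq c_0\bar a\Big(\frac{t_j^2}{64}-Cr^2\Big)-Cm_ja_0\geq c\,t_j^2\bar a\geq\eps^{\frac{\gamma}{1+\gamma}+3\sigma}.\]
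Since $\frac{\gamma}{1+\gamma}+3\sigma<\vartheta$, the theorem follows.
\end{proof}

\end{document}
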